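\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem*{mthm*}{Main Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\title{Low dilatation open books and lens spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The least entropy of a pseudo-Anosov homeomorphism in genus $g$ has order $\frac1g$. We determine the closed 3-manifolds in which this order is attained by monodromies of hyperbolic fibered knots: they are exactly $S^3$ and the lens spaces. In every other manifold, genus times entropy tends to infinity, although there are always examples with entropy $O(\frac{\log g}{g})$. We also give the corresponding classifications for fibered links and for open books supporting a given contact structure.
\end{abstract}

\section{Introduction}

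Let $M$ be a closed, connected, oriented 3-manifold. Call an open book on $M$ \emph{pseudo-Anosov} if its monodromy $f$ is pseudo-Anosov on the interior of the page, or equivalently if its binding is a hyperbolic link. Write $\lambda(f)$ for the dilatation, and let $l_g(M)$ be the least value of $\log\lambda(f)$ among the pseudo-Anosov open books on $M$ with connected binding and page of genus $g$. Such open books exist for all large $g$; see for example \cite{oakley}. Penner's inequality \cite{penner} gives
\[
l_g(M)\geq\frac{\log 2}{12g-8}.
\]
When no condition is placed on $M$, the order $\frac1g$ is attained. We ask for which fixed $M$ it is attained.

Hirose and Kin \cite{hk1} raised the same question for the surface bundles that are 2-fold branched covers of $M$. They obtained the order $\frac1g$ for $S^3$ and for infinitely many other manifolds \cite{hk1,hk2}. For knots in $S^3$, low dilatation examples were given by Dehornoy \cite{dehornoy}. To our knowledge, no obstruction was known for fibered knots in any $M$.

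The \emph{normalized entropy} of a pseudo-Anosov $f:S\to S$ is $\Ent(f)=|\chi(S)|\log\lambda(f)$. Maps for which it is bounded satisfy a strong finiteness property \cite[Theorem 1.1]{flm}.

\begin{thm}[Farb--Leininger--Margalit]\label{flm}
Fix $L$, and let $f$ range over the pseudo-Anosov homeomorphisms of all surfaces of finite type with $\Ent(f)\leq L$. After the singular orbits are removed, the mapping tori of these maps fall into finitely many homeomorphism types.
\end{thm}

Using this theorem we answer the question for every $M$. Throughout, $S^3$ counts as a lens space and $S^1\times S^2$ does not.

\begin{mthm*}
For each closed, connected, oriented 3-manifold $M$ there is a constant $C$ with the following properties.
\begin{enumerate}
\item[(1)] If $M$ is a lens space, then $\frac{1}{Cg}\leq l_g(M)\leq\frac Cg$ for all large $g$.
\item[(2)] If $M$ is not a lens space, then $\lim_{g\to\infty}g\,l_g(M)=\infty$, and $l_g(M)\leq C\frac{\log g}{g}$ for all large $g$.
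\end{enumerate}
\end{mthm*}

The knots giving the upper bound in (2) have bounded volume. So the divergence in (2) cannot be deduced from lower bounds for $\Ent$ in terms of volume, such as \cite{km}.

Call a sequence of pseudo-Anosov open books with pages $F_j$ a \emph{low dilatation sequence} if $|\chi(F_j)|\to\infty$ and the normalized entropies are bounded. Allowing disconnected bindings adds exactly one class of manifolds.

\begin{thm}\label{links}
$M$ has a low dilatation sequence if and only if $M$ is a lens space or fibers over the circle.
\end{thm}

Colin and Honda \cite{ch} showed that every contact structure is supported by a pseudo-Anosov open book with connected binding. Requiring low dilatation singles out the standard structures on lens spaces.

\begin{thm}\label{contact}
A contact structure $\xi$ on $M$ is supported by the members of a low dilatation sequence with connected bindings if and only if $M$ is a lens space and $\xi$ is universally tight.
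\end{thm}

The obstruction arises as follows. By Theorem \ref{flm}, a low dilatation sequence describes $M$ as a sequence of Dehn fillings of one manifold. The class of the page takes the value $0$ or $\pm1$ on each filling slope, so its projective limit vanishes on the slopes that stay constant. Filling only those slopes gives a fibered manifold. The other slopes then cannot approach a Seifert fiber, and this leaves very few ways of obtaining the same $M$ infinitely often.

The examples use McMullen's method of converging rays in a fibered cone \cite{mcmullen}. In lens spaces they come from twisting about a braid axis, as studied in $S^3$ by Baker and Motegi \cite{bm}. In a general manifold we combine an annulus twist \cite{osoinach} with a technique of Li \cite[Section 4]{li}: high powers of Dehn twists are inserted along curves that the monodromy rarely revisits, and the result is shown to be pseudo-Anosov by drilling out those curves.

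Section 2 collects the tools. In Section 3 we state a structure theorem and an existence theorem and deduce the three results above. Sections 4 and 5 prove these two theorems.

We do not determine the exact order in case (2). Is $l_g(M)$ comparable to $\frac{\log g}{g}$ whenever $M$ is not a lens space?

\section{Background}

All manifolds are oriented. A map of a compact surface is called pseudo-Anosov, and a compact 3-manifold hyperbolic, if this holds for the interior. Hyperbolic manifolds have finite volume. For a link $K\subset M$, we write $M\setminus K$ for the compact exterior.

\subsection{Fibered 3-manifolds}

A rational class in $H^1(X;\R)$ is \emph{fibered} if a positive multiple of it is induced by a fibration $X\to S^1$. If $X$ is hyperbolic and $\phi$ is a primitive integral fibered class, then the Thurston norm $\|\phi\|$ is $|\chi|$ of the fiber, and we write $\Ent(\phi)$ for the normalized entropy of the monodromy. For the next theorem see \cite{thurstonnorm,fried,mcmullen}.

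\begin{thm}[Thurston, Fried]\label{cone}
Let $X$ be hyperbolic. The fibered classes are the rational points of finitely many disjoint open sets, each the interior of a rational polyhedral cone. Each such \emph{fibered cone} $\mathcal C$ has the following properties.
\begin{enumerate}
\item[(i)] $\Ent$ extends to a continuous function on $\mathcal C$ which is constant on rays and tends to infinity at the boundary of $\mathcal C\cap\{\|\cdot\|=1\}$.
\item[(ii)] Fix a fibration with class in $\mathcal C$, and a generic vector field tangent to its fibers and transverse to $\partial X$. Let $z$ be its zero set, oriented so as to be dual to the relative Euler class. Then $\|\phi\|=-\phi(z)$ for all $\phi\in\mathcal C$.
\end{enumerate}
\end{thm}

A segment with rational endpoints can leave a fibered cone only at a rational point. Hence, if all its rational points are fibered, it lies in a single fibered cone.

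Let $K$ be a closed $n$-braid in $V=S^1\times D^2$. On $\partial V$ put $l=S^1\times\{\ast\}$ and $m=\{\ast\}\times\partial D^2$. Orient the meridians $\mu$ of $K$ in the same sense as $m$. The \emph{disk class} of $V\setminus K$ is the class of the projection to $S^1$. The following formula is standard.

\begin{lem}\label{braid}
Suppose the braid is pseudo-Anosov with exponent sum $e$. If $\phi$ lies in the fibered cone of the disk class and takes the same value on all meridians $\mu$, then
\[
\|\phi\|=(n-1)\phi(l)+e\,\phi(\mu).
\]
\end{lem}

\begin{proof}
Describe the braid as the roots of a generic loop $Q_\theta$, $\theta\in\R/\Z$, of monic complex polynomials of degree $n$. Then $V\setminus K=\{\epsilon\leq|Q_\theta(w)|\leq R\}$, and $\phi$ is represented by $\phi(l)\,d\theta+\frac{\phi(\mu)}{2\pi}\,d\arg Q$. Apply Theorem \ref{cone}(ii) to the fiberwise gradient of $\log|Q_\theta|$. Its zeros are the $n-1$ critical points of $Q_\theta$, each of index $-1$. The product of the critical values is a constant multiple of the discriminant, which winds $e$ times around $0$.
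\end{proof}

We will also need to make several mapping classes pseudo-Anosov at once.

\begin{lem}\label{coset}
Let $S$ be a surface of finite type with $\chi(S)<0$, let $\mathcal N$ be an infinite normal subgroup of its pure mapping class group, and let $u_1,\dots,u_k$ be mapping classes. There is $\tau\in\mathcal N$ such that every $\tau u_i$, and hence every $u_i\tau$, is pseudo-Anosov.
\end{lem}

\begin{proof}
The curve graph is Gromov hyperbolic, and the pseudo-Anosov classes are those acting loxodromically \cite{mm}. By \cite[Chapter 7]{ivanov}, $\mathcal N$ contains a pseudo-Anosov class $a$, with fixed points $a^\pm$ at infinity. It also contains infinitely many conjugates of $a$ with pairwise disjoint fixed point sets. Choose one, $b$, with $b^+\neq a^-$ and $b^-\neq u_i(a^+)$ for all $i$.

For a vertex $x$, the elements $w_n=a^nb^nu_i$ satisfy $w_nx\to a^+$ and $w_n^{-1}x\to u_i^{-1}(b^-)$. These limits are distinct, so $w_n$ is loxodromic for large $n$. Take $\tau=a^nb^n$.
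\end{proof}

Finally, $\lambda(f)$ is the growth rate of $f$ on the fundamental group. For any homeomorphism of a compact surface, the logarithm of this growth rate is at most the topological entropy \cite[Expos\'e 10]{flp}. Capping boundary circles with disks passes to a quotient group, so it does not increase the growth rate.

\subsection{Hyperbolic geometry}

A mapping torus is hyperbolic exactly when its monodromy is pseudo-Anosov \cite{thurstonbams}. The next lemma is due to Long and Morton \cite{lm}; see \cite[Lemma 1]{li} for a punctured fiber. We include the argument.

\begin{lem}\label{drill}
Let $X$ be the mapping torus of a pseudo-Anosov map $f$ of a compact surface $P$ with $\partial P\neq\emptyset$. If $c$ is an essential, non-peripheral simple closed curve in a fiber, then $Y=X\setminus c$ is hyperbolic.
\end{lem}

\begin{proof}
$Y$ is irreducible because $X$ is irreducible and $c$ is not null-homotopic. It is not Seifert fibered because it has a hyperbolic filling. By Thurston's hyperbolization theorem, it remains to show that every incompressible torus $T\subset Y$ is boundary parallel.

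Isotope $T$ to meet $P'=P\cap Y$ minimally. Cutting $Y$ along $P'$ gives $P\times[0,1]$, whose fundamental group is free, so $T$ is cut into incompressible annuli. Each is vertical or parallel into $P\times\{0,1\}$ \cite[Section 3]{waldhausen}. Call those of the second kind \emph{caps}. By minimality a cap passes over $c$, so its boundary curves are isotopic to $c$.

If there are no caps, then $T$ is $\pi_1$-injective in $X$, and so is boundary parallel in $X$. The product region misses $c$, since $c$ is not peripheral. If there are caps, then two consecutive ones are joined by $k\geq0$ vertical annuli. This gives $f^k(c)=c$, so $k=0$. Thus $T$ consists of caps and can be isotoped into a collar of the boundary torus around $c$, to which it is parallel.
\end{proof}

We use the JSJ decomposition in the following form; see \cite[Chapter 1]{afw}. Suppose incompressible tori cut an irreducible 3-manifold into hyperbolic and Seifert fibered pieces, none of which is $T^2\times I$. These are the JSJ tori if and only if no Seifert fibers on the two sides of a torus match. A Seifert manifold with hyperbolic base orbifold has a unique Seifert fibration. Hence the orders of exceptional fibers in such pieces are invariants of the manifold. By Mostow rigidity, so are the lengths of the shortest geodesics in the hyperbolic pieces.

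\subsection{Dehn surgery}

Let $X$ have boundary tori $T_1,\dots,T_r$, with slopes $m_i\subset T_i$. We write $\Delta$ for the geometric intersection number of slopes.

\begin{thm}[Thurston \cite{thurstonnotes}]\label{surgery}
Let $X$ be hyperbolic, and fill a fixed nonempty set of its boundary tori along slopes $m_{i,j}$ that tend to infinity with $j$. For large $j$ the result is hyperbolic, has smaller volume than $X$, and contains closed geodesics whose lengths tend to $0$.
\end{thm}

Let $\phi$ be an integral fibered class of $X$. Its restriction to each $T_i$ is nonzero. If $\phi(m_i)=0$, the fibration extends over the filling of $T_i$ by meridian disks, and the core is transverse to the fibers. If $\phi(m_i)=\pm1$, a fiber meets $T_i$ in a single longitude of the filling torus. Consequently:
\begin{itemize}
\item[$(\ast)$] If $|\phi(m_i)|\leq1$ for all $i$, with equality for some $i$, then $\phi$ defines an open book on $X(m_1,\dots,m_r)$. The binding consists of the cores with $|\phi(m_i)|=1$. The page is the fiber with its other boundary circles capped by disks.
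\end{itemize}

\section{Reduction}

Consider an open book on a lens space with connected binding $K$. We call it \emph{braided} if there is a genus one Heegaard splitting $V\cup V'$, and an orientation-preserving identification $V=S^1\times D^2$, such that
\begin{itemize}
\item $K$ is the closure of a pseudo-Anosov braid in $V$;
\item the pages meet $V'$ in meridian disks;
\item the class $\phi\in H^1(V\setminus K)$ of the pages lies in the fibered cone of the disk class.
\end{itemize}
It is \emph{positively} or \emph{negatively} braided according as $\phi(\mu)=1$ or $\phi(\mu)=-1$.

\begin{thm}\label{structure}
Suppose that $M$ has a low dilatation sequence.
\begin{enumerate}
\item[(1)] $M$ is a lens space or fibers over the circle.
\item[(2)] If the bindings are connected, then $M$ is a lens space and infinitely many members of the sequence are braided.
\end{enumerate}
\end{thm}

\begin{thm}\label{examples}
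For each $M$ there is a constant $C$ such that the following hold.
\begin{enumerate}
\item[(1)] If $M$ is a lens space, then for all large $g$ it has a positively braided pseudo-Anosov open book of genus $g$ with $\log\lambda\leq\frac Cg$.
\item[(2)] If $M$ fibers over the circle, then it has a low dilatation sequence.
\item[(3)] For all large $g$, $M$ has a pseudo-Anosov open book of genus $g$ with $\log\lambda\leq C\frac{\log g}{g}$, whose binding is a knot of volume at most $C$.
\end{enumerate}
\end{thm}

We first derive the results of the introduction from these two statements.

\begin{proof}[Proof of the Main Theorem]
Part (1) follows from Penner's inequality and Theorem \ref{examples}(1). The upper bound in (2) is Theorem \ref{examples}(3). If $g\,l_g(M)$ is bounded along a subsequence, then the minimizing open books form a low dilatation sequence with connected bindings. By Theorem \ref{structure}(2), $M$ is then a lens space.
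\end{proof}

\begin{proof}[Proof of Theorem \ref{links}]
Combine Theorem \ref{structure}(1) with Theorem \ref{examples}(1) and (2).
\end{proof}

For Theorem \ref{contact} we quote three facts.
\begin{enumerate}
\item[(a)] Suppose the closure in $S^3$ of an $n$-braid with exponent sum $e$ is fibered, with page $F$ satisfying $-\chi(F)=e-n$. Then it supports the tight contact structure. This is \cite[Corollary 1.2]{evhm}, since $e-n$ is the self-linking number of the closed braid.
\item[(b)] An open book on $S^3$ has an integer invariant $H$, the enhancement of the Milnor number. It depends only on the homotopy class of the supported plane field, and it vanishes for the tight structure. Its values on an open book and on the mirror image add up to $b_1$ of the page \cite{rudolph,gg}.
\item[(c)] An oriented lens space has exactly one universally tight contact structure, up to isotopy and reversal of coorientation \cite{eliashberg,honda}.
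\end{enumerate}

\begin{proof}[Proof of Theorem \ref{contact}]
Take a braided open book and lift it to $S^3$. The lift of $V$ is an unknotted solid torus. Choose its product structure so that $l$ is a meridian of the complementary solid torus. The lifted binding is then a closed $n$-braid in the usual sense, say with exponent sum $e$.

The rational classes between $\phi$ and the disk class are fibered, and so are their lifts. Hence the lift $\tilde\phi$ lies in the fibered cone of the disk class. Since $\tilde\phi(l)=0$, Lemma \ref{braid} gives $\|\tilde\phi\|=e\,\phi(\mu)$. Thus $e$ has the sign of $\phi(\mu)$. The lifted page $\tilde F$ meets the complementary solid torus in $|\tilde\phi(m)|=n$ disks, so
\[
-\chi(\tilde F)=|e|-n.
\]
By (a), the lift of a positively braided open book supports the tight structure. For a negatively braided one, (a) applies to the mirror image of the lift, and (b) gives $H=b_1(\tilde F)$ for the lift itself.

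Now suppose $\xi$ is supported by a low dilatation sequence with connected bindings. By Theorem \ref{structure}(2), $M$ is a lens space and infinitely many members are braided. Their lifts all have the same $H$, while $b_1(\tilde F)\to\infty$. So some member is positively braided, and $\xi$ is universally tight.

Conversely, the open books of Theorem \ref{examples}(1) support universally tight structures. By (c), they support any given one, after an isotopy and possibly after reversing the orientation of the pages.
\end{proof}

\section{Proof of Theorem \ref{structure}}

Let $K_j$, $F_j$ and $f_j$ be the bindings, pages and monodromies. Remove the singular orbits of $f_j$ from $M\setminus K_j$. By Theorem \ref{flm}, after passing to a subsequence, the result is a fixed hyperbolic manifold $X$. Let $T_1,\dots,T_r$ be its boundary tori, and let $\phi_j\in H^1(X;\Z)$ be the class of the punctured page. There are slopes $m_{i,j}\subset T_i$ with
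\begin{equation}\label{slopes}
M=X(m_{1,j},\dots,m_{r,j}),\qquad |\phi_j(m_{i,j})|\leq1.
\end{equation}
The value is $\pm1$ at binding components and $0$ at singular orbits. We may assume that the tori belonging to the binding are the same for all $j$.

By the Euler--Poincar\'e formula, $f_j$ has at most $2|\chi(F_j)|$ interior singularities. So $|\chi(F_j)|\leq\|\phi_j\|\leq3|\chi(F_j)|$. It follows that $\|\phi_j\|\to\infty$ and that $\Ent(\phi_j)$ is bounded. By Theorem \ref{cone}(i) we may assume that all $\phi_j$ lie in one fibered cone $\mathcal C$, and that
\[
\bar\phi_j=\phi_j/\|\phi_j\|\longrightarrow\phi\in\mathcal C.
\]
It is essential that the limit lies in the open cone. It need not be rational.

Passing to a further subsequence, we arrange that each $T_i$ is of one of two types. Either $m_{i,j}=m_i$ is independent of $j$, and we call $T_i$ \emph{fixed}, or the slopes $m_{i,j}$ are pairwise distinct, and we call $T_i$ \emph{moving}. Let $E$ be obtained from $X$ by filling the fixed tori along the slopes $m_i$. Then $\partial E$ is the union of the moving tori, and for each $j$ filling them along the $m_{i,j}$ gives $M$.

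Identify $H^1(E;\R)$ with the subspace of $H^1(X;\R)$ that vanishes on the fixed slopes, and put $U=\mathcal C\cap H^1(E;\R)$.

\begin{lem}\label{limit}
$U$ is an open neighborhood of $\phi$ in $H^1(E;\R)$. Every rational class in $U$ is a fibered class of $E$, with fibers transverse to the cores of the fixed fillings.
\end{lem}

\begin{proof}
For a fixed torus, (\ref{slopes}) gives $|\bar\phi_j(m_i)|\leq1/\|\phi_j\|\to0$. So $\phi(m_i)=0$, even if $T_i$ belongs to the binding. Hence $\phi\in U$. A rational class in $U$ is fibered on $X$ and vanishes on the fixed slopes, so its fibration extends over $E$ as in Section 2.3.
\end{proof}

\begin{lem}\label{far}
If $h$ is a slope on a moving torus $T_i$ and $\phi(h)\neq0$, then $\Delta(m_{i,j},h)\to\infty$.
\end{lem}

\begin{proof}
Complete $h$ to a basis $h,h'$ and write $m_{i,j}=p_jh+q_jh'$. By (\ref{slopes}),
\[
p_j\bar\phi_j(h)+q_j\bar\phi_j(h')\to0.
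\]
If $q_j$ were bounded along a subsequence, then $p_j$ would be bounded along it too, since $\bar\phi_j(h)\to\phi(h)\neq0$. This is impossible because the slopes are distinct.
\end{proof}

\begin{lem}\label{three}
$E$ is closed, a solid torus, or $T^2\times I$.
\end{lem}

\begin{proof}
Assume $\partial E\neq\emptyset$. By Lemma \ref{limit}, $E$ fibers with a connected fiber $\Sigma$ that has boundary. If $\Sigma$ is a disk, $E$ is a solid torus. If $\Sigma$ is an annulus, $E$ is $T^2\times I$ or the twisted $I$-bundle over the Klein bottle. We must exclude this twisted bundle and the case $\chi(\Sigma)<0$.

For the twisted bundle, $\pi_1E=\langle a,b\mid bab^{-1}=a^{-1}\rangle$, and the peripheral subgroup is $\langle a,b^2\rangle$. Since $a$ is torsion in homology and $\phi\neq0$, we have $\phi(b^2)\neq0$. Write the filling slope as $a^{q_j}b^{2p_j}$. Lemma \ref{far} gives $|q_j|\to\infty$, so $p_j\neq0$ for large $j$. The normal closure of the slope is generated by the two elements $a^{\pm q_j}b^{2p_j}$. Hence $\pi_1M$ has finite order $4|p_jq_j|\to\infty$, which is absurd.

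Now let $\chi(\Sigma)<0$. Then $E$ is irreducible with incompressible boundary, and $\pi_1E$ is not solvable. Let $Y$ be a JSJ piece of $E$ containing a component of $\partial E$, and let $Y_j$ be its filling along the slopes $m_{i,j}$ on $Y\cap\partial E$. If $Y$ is hyperbolic, then by Theorem \ref{surgery} so is $Y_j$ for large $j$, and its shortest geodesic has length tending to $0$.

Suppose that $Y$ is Seifert fibered, with regular fiber $h$. Its base orbifold is hyperbolic. Indeed, otherwise $Y$ would be a solid torus, $T^2\times I$ or the twisted bundle, and a JSJ piece of this kind that meets $\partial E$ is all of $E$.

We claim that $\phi(h)\neq0$. If not, the rational subspace of classes vanishing on $h$ meets the open set $U$, so it contains a rational class $\psi\in U$. By Lemma \ref{limit}, $\ker\psi\subset\pi_1E$ is the fundamental group of a surface with boundary. Thus $\ker\psi\cap\pi_1Y$ is a free group. It contains the infinite cyclic normal subgroup $\langle h\rangle$, so it is cyclic. Then $\pi_1Y$ is solvable, which contradicts the hyperbolicity of the base. This proves the claim.

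By Lemma \ref{far}, the Seifert fibration extends over $Y_j$ for large $j$, with new exceptional fibers of orders $\Delta(m_{i,j},h)\to\infty$. The Euler characteristic of its base orbifold tends to that of the base of $Y$, so the base is again hyperbolic.

In both cases $Y_j$ is irreducible with incompressible boundary. The other pieces of $E$ are unchanged, and so are the slopes of the Seifert fibers on the JSJ tori. Therefore, for large $j$, the JSJ tori of $E$ are the JSJ tori of $M$, and $Y_j$ is a JSJ piece of $M$ (possibly all of $M$). So the pieces of $M$ contain arbitrarily short geodesics or exceptional fibers of arbitrarily large order. This contradicts the invariance recalled in Section 2.2.
\end{proof}

If $E$ is closed, then $M=E$ fibers by Lemma \ref{limit}. Otherwise $M$ is a union of two solid tori, so it is a lens space or $S^1\times S^2$. This proves part (1).

For part (2), let each $K_j$ be a knot. Its torus is fixed: if it were moving, Lemma \ref{three} would make $M\setminus K_j$ a solid torus, which is not hyperbolic. So all the $K_j$ are images of a single knot $K\subset E$. By Lemma \ref{limit}, $K$ is transverse to a fibration of $E$, and so $[K]\neq0$ in $H_1(E;\R)$. On the other hand, $K_j$ bounds a page in $M$. Hence $E$ is not closed.

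Suppose $M=S^1\times S^2$. A solid torus has only one such filling, so $E=T^2\times I$. Number its boundary tori $T_1,T_2$. Then $m_{1,j}=\pm m_{2,j}$ in $H_1(E)=\Z^2$, and $H_1(M)=\Z^2/\langle m_{1,j}\rangle$. The nonzero class $[K]$ dies in this quotient for at most one $j$, a contradiction. So $M$ is a lens space.

It remains to see that the open books are braided for large $j$. If $E$ is a solid torus, put $V_j=E$, and let $\psi_j$ be the generator of $H^1(E;\Z)$ on the ray of $\phi$. If $E=T^2\times I$, let $V_j$ be its filling along $m_{2,j}$, and let $\psi_j\in H^1(E;\Z)$ be a primitive class vanishing on $m_{2,j}$. By (\ref{slopes}), the lines $\R m_{2,j}$ converge to $\ker\phi$. So we can choose signs to make the rays of $\psi_j$ converge to the ray of $\phi$.

In either case $\psi_j\in\mathcal C$ for large $j$. Its fibration extends to a fibration of the solid torus $V_j$ by disks transverse to $K$, so $K$ is a closed braid in $V_j$. The complementary solid torus is a neighborhood of a singular orbit of $f_j$. The pages therefore meet it in meridian disks, and $V_j\setminus K$ is hyperbolic.

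Finally, $\phi_j$ and $\psi_j$ lie in $\mathcal C$ and vanish on all the slopes that are filled to obtain $V_j\setminus K$ from $X$. So every rational class between them is fibered on $V_j\setminus K$, and they lie in the same fibered cone of $V_j\setminus K$. This proves part (2). \qed

\section{Proof of Theorem \ref{examples}}

\subsection{Lens spaces}

Let $p=|H_1(M)|$. There is a residue class modulo $p$, prime to $p$, such that for every $r$ in this class the filling of $V=S^1\times D^2$ along $pl-rm$ is $M$, as an oriented manifold. Put $n=3p$ and
\[
u_k=\sigma_1^{2k+1}\sigma_2\cdots\sigma_{n-1},\qquad 0\leq k<\tbinom n2.
\]
By Lemma \ref{coset}, there is $\tau$ in the commutator subgroup of the pure braid group such that all $\tau u_k$ are pseudo-Anosov. The closure $K$ of $\tau u_k$ is a knot, and its exponent sum is $n-1+2k$.

Define $\phi_r\in H^1(V\setminus K;\Z)$ by $\phi_r(\mu)=1$ and $\phi_r(l)=3r$. Then $\phi_r(m)=3p$, so $\phi_r(pl-rm)=0$. As $r\to+\infty$, the ray of $\phi_r$ converges to that of the disk class. So for large $r$, $\phi_r$ lies in the fibered cone of the disk class, and $\Ent(\phi_r)$ is bounded.

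By $(\ast)$, $\phi_r$ defines a positively braided open book on $M$. It is pseudo-Anosov for large $r$ by Theorem \ref{surgery}, and $\log\lambda\leq\Ent(\phi_r)/\|\phi_r\|$. The fiber meets $\partial V$ in $\gcd(3r,3p)=3$ circles. By Lemma \ref{braid}, the genus $g$ of the page satisfies
\[
2g-1=\|\phi_r\|-3=(3r+1)(n-1)+2k-3.
\]
Replacing $r$ by $r+p$ increases $g$ by $\binom n2$, and replacing $k$ by $k+1$ increases it by $1$. So these finitely many families contain every large genus, with $\log\lambda\leq C/g$. This proves part (1).

\subsection{Surface bundles}

Write $M$ as the mapping torus of $h:S\to S$, where $S$ is closed and connected and $h$ is the identity on a disk. Mark four points in this disk. By Lemma \ref{coset}, there is $\tau$ in the commutator subgroup of the pure braid group of $S$ on these points such that $\tau h$ is pseudo-Anosov on the punctured surface.

The mapping torus $X$ of $\tau h$ is the exterior of a link $K_1\cup\dots\cup K_4\subset M$. Each strand of $\tau$ traces a null-homologous loop in $S$, so the four components are homologous in $M$. Hence $K_1+K_2-K_3-K_4$ bounds, and there is $\eta\in H^1(X;\Z)$ taking the value $\pm1$ on each meridian.

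The class $\psi$ of the fibration of $X$ vanishes on the meridians. For large $j$, the class $j\psi+\eta$ lies in the fibered cone of $\psi$, so by $(\ast)$ it defines a pseudo-Anosov open book on $M$. Its norm tends to infinity and its normalized entropy tends to $\Ent(\psi)$. This proves part (2).

\subsection{Arbitrary manifolds}

Choose a fibered knot $J\subset M$ \cite{myers}. After stabilizing, we may assume that its page $F$ has genus $d\geq2$. Let the monodromy $h$ be the identity on a collar of $\partial F$. Let $P$ be $F$ minus a small open disk around a point $q$ of this collar, so that $\chi(P)=-2d$.

Let $\delta$ be a simple loop through $q$ that bounds a one-holed torus in $F$. Pushing $q$ around $\delta$ gives a mapping class $\rho=T_{\delta'}T_{\delta''}^{-1}$ of $P$. Here $\delta'$ bounds a one-holed torus in $P$, while $\delta''$ and the boundary circle around $q$ together bound a two-holed torus $W\subset P$.

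Apply Lemma \ref{coset} to the group of point-pushes along null-homologous loops of $F$. We obtain such a point-push $\tau$ for which the maps
\[
f_k=\rho^kh\tau,\qquad 0\leq k<d,
\]
are all pseudo-Anosov. Represent them by diffeomorphisms fixing $\partial P$.

The mapping torus $X_k$ of $f_k$ is the exterior of a link $J\cup K_k\subset M$. Let $\mu_K$ be the meridian of $K_k$, which is the circle around $q$. Let $\mu_J$ be the meridian of $J$, and let $\lambda_J=\partial F$. Orient these curves so that $\lambda_J$ is homologous to $\mu_K$, and so that the class $\psi$ of the fibration has $\psi(\mu_J)=1$. Note that $\psi(\mu_K)=0$.

\begin{lem}\label{shift}
There are classes $\eta_k\in H^1(X_k;\Z)$ with $\eta_k(\mu_K)=1$ and $\eta_k(\mu_J)=0$, an integer $b$ and a sign $\varepsilon$, such that for $0\leq k<d$ and all large $j$,
\[
\|j\psi+\eta_k\|=2dj+b+2\varepsilon k.
\]
\end{lem}

\begin{proof}
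The knot $K_0$ is homologous to $\mu_J$ in $M\setminus J$, so it is null-homologous in $M$. Let $\eta_0$ be dual to a Seifert surface.

Place $\delta'$ and $\delta''$ in different fibers of $X_0$, and let $Z$ be their exterior. Then $X_k$ is the filling of $Z$ along slopes $\pm\frac1k$ with respect to the fiber framings. We have $\eta_0(\delta')=0$ and $\eta_0(\delta'')=\pm1$.

Let $w\in H^1(Z;\Z)$ be dual to the copy of $W$ in the fiber of $\delta''$. It takes the value $\pm1$ on the meridian of $\delta''$. It vanishes on the longitude of $\delta''$, on the torus around $\delta'$, and on $\mu_K$ and $\mu_J$. So, for the correct orientation of $W$, the class $\eta_k=\eta_0+kw$ vanishes on both filling slopes. It extends over $X_k$ and has the required values on $\mu_K$ and $\mu_J$.

Choose the vector field in Theorem \ref{cone}(ii) for $X_0$ so that near $\delta'$ and $\delta''$ it is the constant field along the circle factor of an annulus. Dehn twists preserve this field. It therefore defines a vector field on every $X_k$, with the same zero set $z\subset Z$. By the Poincar\'e--Hopf theorem, $w(z)=\pm\chi(W)=\mp2$ and $\psi(z)=-2d$. For large $j$, the class $j\psi+\eta_k$ lies in the fibered cone of $\psi$, and the formula follows with $b=-\eta_0(z)$.
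\end{proof}

Fix $k$ and drop it from the notation. The class $j\psi+\eta$ takes the value $1$ on $\mu_K$ and vanishes on $\mu_J-j\lambda_J$. So it defines an open book, but on a manifold obtained from $M$ by surgery on $J$. We undo this surgery by twisting along a parallel curve.

Let $c\subset P$ be a curve that bounds a pair of pants together with $\lambda_J$ and $\mu_K$. It is essential, non-peripheral and null-homologous in $P$, and it is parallel to $\partial F$ in $F$. Let $X^j$ be the mapping torus of $T_c^{\pm j}f$, with the sign chosen as follows. Filling $X^j$ along $\mu_K$ gives the mapping torus of $T_{\partial F}^{\pm j}h$. This is homeomorphic to $M\setminus J$, by a homeomorphism that changes $\mu_J$ by $\pm j\lambda_J$. We choose the sign so that $\mu_J-j\lambda_J$ corresponds to the meridian of $J$. Then
\begin{equation}\label{back}
X^j(\mu_K,\ \mu_J-j\lambda_J)=M.
\end{equation}

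\begin{lem}\label{slow}
There is $C$ such that, for large $j$, $X^j$ has a fibration with the following properties. Its class takes the value $1$ on $\mu_K$ and $\lambda_J$, and the value $j$ on $\mu_J$. Its fiber has $|\chi|=\|j\psi+\eta\|$. Its monodromy has a representative of topological entropy at most $C\frac{\log j}{j}$.
\end{lem}

\begin{proof}
Let $\theta:X\to\R/\Z$ be the fibration, and let $v$ generate the suspension flow, so that $d\theta(v)=1$. Let $A$ be an annular neighborhood of $c$ in the fiber $\theta=0$. Since $\eta(c)=0$, we can represent $\eta$ by a closed 1-form $\omega$ that vanishes near $A$. For large $j$, the form $\omega_j=j\,d\theta+\omega$ satisfies $\omega_j(v)\geq j/2$. So it defines a fibration of $X$ in the class $j\psi+\eta$, and $A$ lies in one of its fibers.

The manifold $X^j$ is obtained by cutting $X$ along $A$ and regluing by $T_c^{\pm j}$, supported in the interior of $A$. Near $A$ we have $\omega_j=j\,d\theta$, so both $v$ and $\omega_j$ pass to $X^j$. There $\omega_j$ again defines a fibration. The fibers disjoint from $A$ are unchanged, and so are the periods on the boundary. This gives the first two properties.

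On $X^j$, the field $v$ generates the suspension flow of $T_c^{\pm j}f$. This diffeomorphism of $P$ has Lipschitz constant at most $C_0j$, with $C_0$ independent of $j$. So the flow has topological entropy at most $2\log(C_0j)$. A fiber of $\omega_j$ is a cross section with return time at most $2/j$. By Abramov's formula and the variational principle, its first return map has topological entropy at most $4\log(C_0j)/j$.
\end{proof}

By $(\ast)$, (\ref{back}) and Lemma \ref{slow}, we obtain an open book on $M$ with connected binding. The exterior of the binding is the filling of $X\setminus c$ along the slope $\mu_J-j\lambda_J$ at $J$ and the slope $\pm\frac1j$ at $c$. By Lemma \ref{drill} and Theorem \ref{surgery}, it is hyperbolic for large $j$, with volume less than that of $X\setminus c$. So the open book is pseudo-Anosov, and $\log\lambda\leq C\frac{\log j}{j}$.

Exactly one boundary circle of the fiber is capped, since its class takes the value $1$ on $\lambda_J$. By Lemma \ref{shift}, the genus $g$ of the page satisfies
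\[
2g=2dj+b+2\varepsilon k.
\]
As $k$ runs from $0$ to $d-1$ and $j$ runs over the large integers, every large $g$ occurs, and $j$ is comparable to $g$. This proves part (3) and completes the proof of Theorem \ref{examples}. \qed

\end{document}
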